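# The Brauer–Manin obstruction on quartic del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming finiteness of Tate–Shafarevich groups of genus 2 Jacobians, we prove the Colliot-Thélène–Sansuc conjecture for all del Pezzo surfaces of degree 4 over all number fields. Schinzel's hypothesis is not used, and there is no restriction on the Brauer group or on the Galois action. Combined with the recent 2-converse theorem for elliptic curves, the same argument proves the Hasse principle for nonsingular pairs of diagonal quadratic forms in six variables over $\mathbf Q$.

## 1. Introduction

Let $X$ be a del Pezzo surface of degree 4 over a number field $k$, that is, a smooth intersection of two quadrics in $\mathbf P^4$. Colliot-Thélène and Sansuc [CS80] conjectured that $X(k)$ is dense in the Brauer–Manin set $X(\mathbf A_k)^{\rm Br}$. Salberger and Skorobogatov [SS91] proved this when $X(k)\ne\emptyset$, so the problem is to find one point. The best previous results are as follows.

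* The conjecture holds when $X$ has Picard rank at least 2, by work of Colliot-Thélène, Sansuc, Swinnerton-Dyer and Salberger (see the introduction to [CS26]).
* Assume Schinzel's hypothesis and finiteness of Ш for elliptic curves. Building on [SD95, CSS98], Wittenberg [Wi07] then proved the conjecture for many surfaces with trivial Brauer group, including the general one. Under the same hypotheses, Várilly-Alvarado and Viray [VV14] treated the surfaces "of BSD type", whose Brauer group is nontrivial.
* Assuming only finiteness of Ш for genus 2 Jacobians, Morgan and Skorobogatov [MS] proved it when the characteristic polynomial of the pencil is irreducible, and when it is completely split and the Brauer group is trivial. All these surfaces have trivial Brauer group. They announce work of Lyczak and Morgan on instances with nontrivial Brauer group, which I have not seen.
* Colliot-Thélène and Skorobogatov [CS26] proved it for certain families over $\mathbf Q$, using the converse theorems for elliptic curves announced by OpenAI.

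We treat all surfaces, under a hypothesis contained in that of [MS].

**Theorem A.** *Let $k$ be a number field. Assume that $\text{Ш}(J/L)[2^\infty]$ is finite whenever $L/k$ has odd degree and $J$ is the Jacobian of a genus 2 curve over $L$ with $2^\infty$-Selmer corank 1. Then $X(k)$ is dense in $X(\mathbf A_k)^{\rm Br}$ for every del Pezzo surface $X$ of degree 4 over $k$.*

I do not know how to remove the hypothesis on Ш. Unconditionally, the proof shows that any counterexample to the conjecture yields a genus 2 Jacobian with infinite Ш.

For smooth intersections of two quadrics in $\mathbf P^n$, the Hasse principle is known for $n\ge7$ [HB18], and a recent preprint [P6] treats $n=6$. For $n=5$ it has been known in general only under the conjectures used in [Wi07] or [MS]. Our second result relies on the following theorem, which is at present available as a preprint and is not used for Theorem A.

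**2-converse theorem** [OA]. *An elliptic curve over $\mathbf Q$ with a rational point of order 2 and $2^\infty$-Selmer corank at most 1 has finite Tate–Shafarevich group.*

**Theorem B** (using [OA]). *A smooth intersection of two diagonal quadrics in $\mathbf P^5_{\mathbf Q}$ has a rational point if it has a point over every completion of $\mathbf Q$.*

**Method.** As in [MS], we replace $X$ by a family of 2-coverings of Jacobians and find a locally soluble fibre over an extension of odd degree. We then pass to quadratic twists.

The new ingredient is Theorem 2.1, a twisting theorem with no hypothesis on the Galois action on the 2-torsion. In [HS16, Hz19, Mo, MS], that action is simple or trivial on each factor. We first enlarge the Selmer group. We then twist, without changing its dimension, until its elements are as independent as possible. This lets us prescribe the Cassels–Tate pairing, and the classes that survive every twist can be paired off against the new ones.

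## 2. A twisting theorem

Let $k$ be a number field with absolute Galois group $G_k$. Let $A=A_1\times\dots\times A_r$, where $A_\nu$ is the Jacobian of a curve $y^2=F_\nu(t)$ with $F_\nu$ separable of odd degree at least 3. Put $M=A[2]=\bigoplus M_\nu$, with Weil pairing $e\colon M\times M\to\mathbf F_2$.

For $d\in k^\times$, let $\chi_d\colon G_k\to\mathbf F_2$ be the associated character and $A^d$ the quadratic twist. We identify $A^d[2]$ with $M$. We write:

* $W_v(A)\subset H^1(k_v,M)$ for the Kummer image of $A(k_v)$;
* ${\rm Sel}(A)\subset H^1(k,M)$ for the 2-Selmer group;
* $\kappa_A\colon M^{G_k}\to{\rm Sel}(A)$ for the Kummer map on rational 2-torsion;
* $\langle\ ,\ \rangle_A$ for the $\mathbf F_2$-valued Cassels–Tate pairing on ${\rm Sel}(A)$.

We use three known facts.

**(F1)** $W_v(A)$ is its own annihilator under the local Tate pairing. At odd places of good reduction it is the unramified subgroup [Mi06, I.3].

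**(F2)** The Cassels–Tate pairing on $\text{Ш}(A_\nu)[2^\infty]$ is alternating, and its kernel is the maximal divisible subgroup [PS99].

**(F3)** By [Yu16, Theorem 5.11], which extends a theorem of Kramer,
$$\dim{\rm Sel}(A_\nu^d)-\dim{\rm Sel}(A_\nu)\equiv\sum_v\dim\frac{W_v(A_\nu)}{W_v(A_\nu)\cap W_v(A_\nu^d)}\pmod 2 .$$

Fix a finite Galois extension $E/k$ containing $k(M,\sqrt{-1})$. Put $G={\rm Gal}(E/k)$, $\Gamma=G_E$ and
$$V_0(A)={\rm Sel}(A)\cap H^1(G,M).$$
A class $a\in H^1(k,M)$ restricts to a homomorphism $\Gamma\to M$ with $a(g\tau g^{-1})=g\,a(\tau)$. This restriction vanishes exactly when $a\in H^1(G,M)$.

For $\tau\in\Gamma$, define $\varphi_\tau\in\prod{\rm End}(M_\nu)$ by $\tau x=x+\varphi_\tau(2x)$ for $x\in A[4]$. The map $\tau\mapsto\varphi_\tau$ is additive. Let $\Phi(A)$ be its image. We have
$$\varphi_{g\tau g^{-1}}=g\varphi_\tau g^{-1},\qquad \kappa_A(m)(\tau)=\varphi_\tau m .$$
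Twisting by $d$ replaces $\varphi_\tau$ by $\varphi_\tau+\chi_d(\tau)$.

**Theorem 2.1.** *Let $\delta=(\delta_\nu)\in V_0(A)$ with all $\delta_\nu\neq0$. Suppose that:*

*(a) the additive group $\Phi(A)$ contains $1$, is spanned by its invertible elements, and generates the algebra $\prod{\rm End}(M_\nu)$;*

*(b) $\langle\delta,V_0(A)\rangle_A=0$;*

*(c) $\dim{\rm Sel}(A_\nu)-\dim M_\nu^G$ is odd for every $\nu$.*

*Then there is $d\in k^\times$ such that every $A_\nu^d$ has $2^\infty$-Selmer corank 1, the class $\delta$ lies in ${\rm Sel}(A^d)$, and its image lies in the maximal divisible subgroup of $\text{Ш}(A^d)[2^\infty]$.*

**Convention for §§2–3.** The module $M$ and its cohomology and Selmer groups are sums of components indexed by $\nu$. Their subspaces, bases, linear maps and bilinear forms are understood to respect this decomposition. In particular, ${\rm End}(M)$ means $\prod{\rm End}(M_\nu)$. Statements about dimensions are meant in each component. Theorem A needs only $r=1$.

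### Twists ramified at two primes

The letter $S$ denotes a finite set of places containing the archimedean places, those above 2, those ramified in $E$, and those of bad reduction for $A$.

An *$S$-twist* is an element $d\in k^\times$ that is a square at each place of $S$ and has odd valuation at exactly two primes $p,q$, both completely split in $E$. For $v\in\{p,q\}$ we choose a decomposition group $G_v\subset\Gamma$ and a Frobenius element $\sigma_v\in G_v$.

Each element of $H^1(k_v,M)={\rm Hom}(G_v,M)$ is uniquely the sum of an unramified homomorphism $\sigma_v\mapsto x$ and a homomorphism $\chi_d\cdot m$. We denote it by $(x,m)$. Since $-1$ is a square in $k_v$, the Tate pairing of $(x,m)$ and $(x',m')$ is $e(x,m')+e(m,x')$.

**Lemma 2.2.** *Let $d$ be an $S$-twist. Then $W_v(A^d)=W_v(A)$ for $v\ne p,q$. For $v\in\{p,q\}$,*
$$W_v(A)=\{(x,0):x\in M\},\qquad W_v(A^d)=\{(\varphi_{\sigma_v}m,m):m\in M\}.\tag{1}$$
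*Moreover $V_0(A^d)=V_0(A)$, and conditions (a) and (c) pass from $A$ to $A^d$.*

*Proof.* The first assertion follows from (F1). For $v\in\{p,q\}$, the class $(\varphi_{\sigma_v}m,m)$ is the Kummer image of $m\in A^d(k_v)[2]$. These classes exhaust $W_v(A^d)$, which has order $|M|$ because $v\nmid2$.

Classes in $H^1(G,M)$ vanish at $p$ and $q$, so $V_0$ is unchanged. The groups $\Phi(A)$ and $\Phi(A^d)$ agree modulo scalars, and inertia at $p$ gives $1\in\Phi(A^d)$. Thus they are equal when (a) holds. Finally, (c) follows from (F3). ∎

The next formula is of the kind used by Smith [Sm16], Harpaz [Hz19] and Morgan [Mo].

**Lemma 2.3.** *Let $a,a'$ be cocycles representing elements of ${\rm Sel}(A)$. There is a continuous function $\psi\colon G_k\to\mathbf F_2$ with*
$$\psi(\sigma\tau)=\psi(\sigma)+\psi(\tau)+e(a(\sigma),\sigma a'(\tau)).\tag{2}$$
*If $S$ is large enough, and $d$ is any $S$-twist such that $a,a'$ vanish at $\sigma_p$ and $\sigma_q$, then $a,a'\in{\rm Sel}(A^d)$ and*
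$$\langle a,a'\rangle_{A^d}=\langle a,a'\rangle_A+\psi(\sigma_p)+\psi(\sigma_q).$$

*Proof.* By (F1), the class of $a\cup a'$ in $H^2(k,\mu_2)$ is locally trivial, hence zero. This gives $\psi$.

Recall the definition of the pairing [PS99, §12.2]. Choose an $A[4]$-valued cochain $\tilde a$ with $2\tilde a=a$. Choose a 2-cochain $\varepsilon$ with values in $\bar k^\times$, written additively, with $\partial\varepsilon=\partial\tilde a\cup a'$. For each $v$, choose a local $A[4]$-valued cocycle $\tilde a_v$ with $2\tilde a_v=a$ whose class comes from $A(k_v)$. Then
$$\langle a,a'\rangle_A=\sum_v{\rm inv}_v\big((\tilde a-\tilde a_v)\cup a'-\varepsilon\big).$$
Take $S$ so large that, outside $S$, the cochains $\tilde a,a',\psi,\varepsilon$ are unramified and $\varepsilon$ has unit values.

Lemma 2.2 gives $a,a'\in{\rm Sel}(A^d)$. For $A^d$, the same cochain $\tilde a$ has coboundary $\partial\tilde a+\chi_d\cup a$. We may therefore use $\varepsilon+\chi_d\cup\psi$ in place of $\varepsilon$.

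At $v\in S$ the two local terms agree. Outside $S\cup\{p,q\}$ both come from unramified cocycles with unit values, so both vanish. For $v\in\{p,q\}$, the cocycle $a'$ vanishes on $G_v$, and $\psi$ is an unramified character of $G_v$. The local terms differ by ${\rm inv}_v(\chi_d\cup\psi)=\psi(\sigma_v)$. ∎

The next proof uses a pigeonhole device familiar from the work of Shafarevich and from [KLR05].

**Lemma 2.4.** *Suppose given $S$, a finite Galois extension $\Omega/k$ containing $E$, and $\sigma\in\Gamma$. There are an $S$-twist $d$ and a linear map $c\colon M\to H^1(k,M)$ with the following properties.*

1. *The primes $p,q$ are unramified in $\Omega$, and $\sigma_p,\sigma_q$ agree with $\sigma$ on $\Omega$.*
2. *The class $c(m)$ is trivial at $S$, is unramified outside $\{p,q\}$, and equals $(0,m)$ at $p$ and at $q$.*
3. *Every element of ${\rm Gal}(\Omega/E)$ lifts to an element of $\Gamma$ at which $\chi_d$ and all $c(m)$ vanish.*

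*Proof.* Enlarge $S$ so that $\Omega/k$ is unramified outside $S$ and $\mathcal O_{E,S}$ is principal. Choose inductively prime ideals $\mathfrak p_j=(\pi_j)$ of $\mathcal O_{E,S}$, for $j\ge1$, lying over distinct primes of $k$ that split completely in $E$. We require that $\mathfrak p_j$ have $\sigma|_\Omega$ as a Frobenius element, and that
$$\Big(\frac{g\pi_i}{\mathfrak p_j}\Big)=\Big(\frac{g\pi_i}{\mathfrak p_i}\Big)\qquad(i<j,\ 1\ne g\in G).\tag{3}$$
This is possible by Chebotarev's theorem. Indeed, each $E(\sqrt{g\pi_i})$ is ramified at the prime $g\mathfrak p_i$, where $\Omega$ and all the other quadratic extensions in question are unramified.

By the pigeonhole principle there are $i<j$ such that $\rho=\pi_i\pi_j$ is a square at every place above $S$, and
$$\Big(\frac{g\pi_i}{\mathfrak p_i}\Big)=\Big(\frac{g\pi_j}{\mathfrak p_j}\Big)\qquad(g\neq1).$$
Let $g\ne1$. This equality and (3) show that $g\rho$ is a square at $\mathfrak p_j$. Hilbert reciprocity for the symbol $(g\rho,\pi_i)$ gives
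$$\Big(\frac{g\rho}{\mathfrak p_i}\Big)=\Big(\frac{\pi_i}{g\mathfrak p_i}\Big)\Big(\frac{\pi_i}{g\mathfrak p_j}\Big)=1,$$
where the last equality is (3) for $g^{-1}$. So $g\rho$ is also a square at $\mathfrak p_i$.

Let $p,q$ lie below $\mathfrak p_i,\mathfrak p_j$. Choose the decomposition groups above $\mathfrak p_i,\mathfrak p_j$ so that property 1 holds. Put
$$d=N_{E/k}\rho,\qquad c(m)={\rm cores}_{E/k}(\chi_\rho\cdot m).$$
Then $d$ is an $S$-twist, and $c(m)$ is trivial at $S$ and unramified outside $\{p,q\}$. On $\Gamma$ we have
$$\chi_d=\sum_{g\in G}\chi_{g\rho},\qquad c(m)=\sum_{g\in G}\chi_{g\rho}\cdot gm .$$
On $G_p$ and $G_q$ only the terms with $g=1$ survive, which proves property 2. Property 3 holds because $E(\sqrt{g\rho}:g\in G)$ is linearly disjoint from $\Omega$ over $E$, again by ramification. ∎

## 3. Proof of Theorem 2.1

Write $V={\rm Sel}(A)$, $V_0=V_0(A)$, $\Phi=\Phi(A)$ and $\kappa=\kappa_A$. For $\tau\in\Gamma$, define $l_\tau\in{\rm Hom}(V,M)$ by $l_\tau(a)=a(\tau)$.

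Whenever we use Lemma 2.4, we take $S$ large enough for Lemma 2.3 to apply to all pairs from $V_0$. We take $\Omega$ large enough that the corresponding functions $\psi$ factor through ${\rm Gal}(\Omega/k)$, and that $l_\tau,\varphi_\tau$ depend only on $\tau|_\Omega$. Then $\psi(\sigma_p)=\psi(\sigma_q)$, so the pairing on $V_0$ is unchanged. By Lemma 2.2, $A^d$ satisfies all the hypotheses of the theorem, and we may replace $A$ by $A^d$.

### Step 1. Enlarging the Selmer group

Apply Lemma 2.4 with $\sigma=1$. By (1), ${\rm Sel}(A^d)$ contains $V\oplus c(M)$. Repeating this, we may assume
$$\dim V\ge 2\dim V_0+2\dim M.\tag{4}$$

### Step 2. Making the Selmer classes independent

Put $V_1=V_0\oplus\kappa(M^G)$. The sum is direct and $\kappa$ is injective, as one sees by evaluating at an element $\tau$ with $\varphi_\tau=1$. We shall arrange, without changing $\dim V$, that
$$\text{every linear map }V/V_1\to M\text{ equals }l_\tau\text{ for some }\tau\in\Gamma.\tag{5}$$

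Apply Lemma 2.4 to an element $\sigma$ for which $\varphi=\varphi_\sigma$ is invertible. By (1),
$$j(a)=a+c\big(\varphi^{-1}a(\sigma)\big)$$
defines an injection $j\colon V\to{\rm Sel}(A^d)$.

This map is surjective. Let $a'\in{\rm Sel}(A^d)$ have local components $(\varphi m_p,m_p)$ and $(\varphi m_q,m_q)$. Global reciprocity for $a'\cup c(m)$ gives $e(\varphi(m_p+m_q),m)=0$ for all $m\in M$. Hence $m_p=m_q$. Then $a=a'-c(m_p)$ lies in $V$, and $j(a)=a'$.

Consider the additive group
$$\mathcal N(A)=\{(l_\tau,\varphi_\tau):\tau\in\Gamma\}\subset{\rm Hom}(V,M)\oplus{\rm End}(M).$$
Identify ${\rm Sel}(A^d)$ with $V$ through $j$. Property 3 of Lemma 2.4 shows that $\mathcal N(A^d)\supset\mathcal N(A)$. An inertia element at $p$ shows that $\mathcal N(A^d)$ also contains $(\varphi_\sigma^{-1}l_\sigma,1)$.

The ambient group is finite. After finitely many such twists we may therefore assume that $\mathcal N=\mathcal N(A)$ satisfies
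$$(l,\varphi)\in\mathcal N,\ \ \varphi\text{ invertible}\quad\Longrightarrow\quad(\varphi^{-1}l,1)\in\mathcal N.\tag{6}$$

Let $\mathcal N_0=\{l:(l,0)\in\mathcal N\}$. Take $l\in\mathcal N_0$ and $(l',\varphi)\in\mathcal N$ with $\varphi$ invertible. Applying (6) to $(l',\varphi)$ and $(l'+l,\varphi)$ and subtracting gives $\varphi^{-1}l\in\mathcal N_0$. Thus $\mathcal N_0$ is stable under $\varphi^{-1}$, hence under $\varphi$. By (a), it is an ${\rm End}(M)$-submodule of ${\rm Hom}(V,M)$. Consequently
$$\mathcal N_0={\rm Hom}(V/V',M),$$
where $V'$ is the common kernel of its elements. Clearly $V_1\subset V'$.

Conversely, let $a\in V'$. Then $a(\tau)=\lambda(\varphi_\tau)$ for an additive map $\lambda\colon\Phi\to M$. Put $m=\lambda(1)$. By (6), $\lambda(\varphi)=\varphi m$ for invertible $\varphi\in\Phi$, and hence for all $\varphi\in\Phi$ by (a).

If $\varphi_\tau=1$, then also $\varphi_{g\tau g^{-1}}=1$, so $gm=a(g\tau g^{-1})=m$. Thus $m\in M^G$. The class $a-\kappa(m)$ vanishes on $\Gamma$, so it lies in $V_0$. This proves $V'=V_1$, and hence (5).

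### Step 3. Choosing two Frobenius elements

By (4) we can write
$$V=V_0\oplus\kappa(M^G)\oplus U_1\oplus U_2,\qquad \dim U_1\ge\dim V_0,\quad \dim U_2=2\dim M-2\dim M^G .$$
Put $U=V_0\oplus U_1$. Its dimension is odd by (c).

There is an alternating form $\omega$ on $U$ that agrees with $\langle\ ,\ \rangle_A$ on $V_0$ and whose radical is spanned by the $\delta_\nu$. To construct it, work in one component and put $\delta_\nu$ in the radical, as (b) permits. Pair a complement of $\delta_\nu$ in $V_0$ perfectly with a subspace of $U_1$, which we declare isotropic. A complement of that subspace in $U_1$ has even dimension. Give it a nondegenerate alternating form, orthogonal to the rest.

Let
$$Z=\{(x,y)\in M\oplus M:\ x+y\in(M^G)^\perp\}.$$
It has dimension $2\dim M-\dim M^G$. Choose a surjection $(l,l')\colon V\to Z$ with kernel $U$ that sends $\kappa(m)$ to $(m,m)$.

If $\varphi_\tau=1$, then $l-l_\tau$ kills $V_1$. By (5), there is therefore $\sigma\in\Gamma$ with $l_\sigma=l$.

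Choose cocycles $a_1,\dots,a_n$ representing a basis of $U$, with $a_1,\dots,a_s$ a basis of $V_0$. For $i<j$ in the same component, choose $\psi_{ij}$ for the pair $a_i,a_j$ as in Lemma 2.3. Let $\Psi(\tau)$ be the alternating form on $U$ with $\Psi(\tau)(a_i,a_j)=\psi_{ij}(\tau)$. By (2), $\Psi$ is additive on the subgroup of $\Gamma$ where all the $a_i$ vanish.

Let $\mathcal C\subset\Gamma$ be the subgroup generated by the commutators $[g,\tau]=g\tau g^{-1}\tau^{-1}$ with $g\in G_k$ and $\tau\in\Gamma$.

**Claim.** *There is $z\in\mathcal C$ with $l_z=l+l'$ and $\Psi(z)=\omega-\langle\ ,\ \rangle_A|_U$.*

*Proof.* Fix lifts to $G_k$ of the elements of $G$. We have $l_{[g,\tau]}=(g-1)l_\tau$. The map $l+l'$ kills $V_1$ and takes values in $(M^G)^\perp=\sum_g(g-1)M$. By (5), it equals $l_{z_0}$ for some $z_0\in\mathcal C$.

For $i\le s$, the cocycle $a_i$ vanishes on $\Gamma$, so $\psi_{ij}$ is additive on $\Gamma$. Applying (2) to both sides of $g\tau=(g\tau g^{-1})g$ gives
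$$\psi_{ij}([g,\tau])=e(a_i(g),g\,a_j(\tau))\qquad(i\le s).\tag{7}$$
In particular, $\Psi(z_0)$ vanishes on $V_0\times V_0$. Put $\mathcal C_0=\{z\in\mathcal C:l_z=0\}$. It now suffices to show that $\Psi(\mathcal C_0)$ contains every alternating form vanishing on $V_0\times V_0$.

For $j>s$, let $a_j^*$ be the $j$-th coordinate function on $U$, extended by zero on $\kappa(M^G)\oplus U_2$. For $m$ in the corresponding component $M_\nu$, use (5) to choose $\tau(j,m)\in\Gamma$ with $l_{\tau(j,m)}=a_j^*\cdot m$.

First let $s<i<j$, and choose $m,m'$ with $e(m,m')=1$. The commutator of $\tau(i,m)$ and $\tau(j,m')$ lies in $\mathcal C_0$. By (2), $\psi_{ij}$ takes the value 1 on it, and every other $\psi_{i'j'}$ takes the value 0. So the entries with $s<i<j$ can be changed freely.

It remains to prescribe the entries with $i\le s<j$. Fix $j>s$, lying in component $\nu$. For any family $(m_g)_{g\in G}$ in $M_\nu$ with $\sum(g-1)m_g=0$, the element
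$$z=\prod_g[g,\tau(j,m_g)]$$
lies in $\mathcal C_0$. By (7), for $i\le s$ we have
$$\psi_{ij}(z)=\sum_g e(a_i(g),gm_g),\qquad \psi_{ij'}(z)=0\quad(j'\ne j).$$

Suppose that the resulting vectors $(\psi_{ij}(z))_i$ do not take all possible values. Then there is a nontrivial linear combination $\beta$ of the $a_i$ with $i\le s$ in component $\nu$ such that $\sum e(\beta(g),gm_g)=0$ whenever $\sum(g-1)m_g=0$. By linear algebra there is $x\in M_\nu$ with
$$e(\beta(g),gm)=e(x,(g-1)m)=e(x-gx,gm)$$
for all $g$ and $m$. Thus $\beta$ is a coboundary, contradicting the independence of the classes $a_i$. ∎

### Step 4. The last twist

Take $S$ large enough for Lemma 2.3 to apply to all the $\psi_{ij}$. Choose distinct primes $p,q\notin S$ whose Frobenius elements agree with $\sigma$ and $\sigma z$ on a large finite Galois extension of $k$. We take this extension to contain $E$, the fields cut out by $V$ and the $\psi_{ij}$, and all quadratic extensions of $k$ unramified outside $S$.

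Since $z$ is a product of commutators, $p$ and $q$ have the same Frobenius in each of these quadratic extensions. Let $\mathbf I_k$ be the idele group. By class field theory, an idele with uniformisers at $p,q$ and 1 elsewhere lies in $k^\times\,\mathbf I_k^2\prod_{v\notin S}\mathcal O_v^\times$. This gives an $S$-twist $d$ ramified at $p$ and $q$.

We have $U\subset{\rm Sel}(A^d)$. Let $a'\in{\rm Sel}(A^d)$, and let $m_p,m_q$ be the second coordinates of its components at $p,q$. For every $a\in V$, global reciprocity for $a\cup a'$ gives
$$e(l(a),m_p)+e(l'(a),m_q)=0 .$$
So $(m_p,m_q)$ annihilates $Z$, which means that $m_p=m_q\in M^G$. The class $a'-\kappa_{A^d}(m_p)$ vanishes at $p$ and $q$, so it lies in $U$. Therefore
$${\rm Sel}(A^d)=U\oplus\kappa_{A^d}(M^G).$$

By Lemma 2.3 and the Claim, $\langle\ ,\ \rangle_{A^d}$ restricts to $\omega$ on $U$. Rational points lie in the radical. So the radical of the pairing on ${\rm Sel}(A_\nu^d)$ is spanned by $\delta_\nu$ and $\kappa_{A^d}(M_\nu^G)$, and has dimension $1+\dim M_\nu^G$.

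By (F2), $\text{Ш}(A^d_\nu)[2^\infty]\cong(\mathbf Q_2/\mathbf Z_2)^t\oplus H\oplus H$ with $H$ finite. The radical is the preimage of $\text{Ш}[2]\cap2\text{Ш}$. Comparing dimensions gives
$$1={\rm rank}\,A_\nu^d(k)+t+2\dim(2H)[2].$$
Hence the $2^\infty$-Selmer corank is 1 and $2H=0$. The radical, and in particular $\delta_\nu$, maps into the divisible subgroup. This proves Theorem 2.1. ∎

## 4. A family of 2-coverings

Let $f=f_1\cdots f_r\in k[t]$ be separable, with each $f_\nu$ monic of odd degree at least 3. Put $R=k[t]/(f)=\prod R_\nu$, and let $\theta$ denote the class of $t$. Fix constants $\gamma_\nu\in k^\times$. Over
$$B=\{(b,d)\in\mathbf A^2: d\,f(b)\ne0\},$$
let $\mathcal J=\prod\mathcal J_\nu$, where $\mathcal J_\nu$ is the Jacobian of
$$y^2=\gamma_\nu\, d\,(t-b)f_\nu(t).$$
These curves have the rational Weierstrass point $(b,0)$, so the fibres of $\mathcal J$ are of the form considered in §2. Varying $d$ gives their quadratic twists.

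For each root $\theta_i$ of $f_\nu$, put $\epsilon_i=[(\theta_i,0)-(b,0)]$. These classes generate $\mathcal J_\nu[2]$, subject to the single relation $\sum\epsilon_i=0$. Their Weil pairings are $e(\epsilon_i,\epsilon_j)=1$ for $i\ne j$. Thus the 2-torsion is a fixed Galois module $M=\bigoplus M_\nu$, where
$$M_\nu\cong({\rm Res}_{R_\nu/k}\,\mu_2)/\mu_2\cong\ker\big(N\colon{\rm Res}_{R_\nu/k}\,\mu_2\to\mu_2\big).$$

For a field $F\supset k$ we have $H^1(F,M_\nu)=(R_\nu\otimes F)^\times/F^\times(R_\nu\otimes F)^{\times2}$. On degree zero divisors avoiding the points $(\theta_i,0)$, the Kummer map is the usual one [PSc97]:
$$\sum n_PP\longmapsto\prod(t(P)-\theta)^{n_P},\tag{8}$$
with the points at infinity omitted.

Fix $\delta=(\delta_\nu)\in H^1(k,M)$. Let $\mathcal P\to B$ be the corresponding $\mathcal J$-torsor. It comes with a 2-covering $\mathcal P\to\mathcal J$. The fibre of this covering at a point is an $M$-torsor, whose class is $\delta$ plus the Kummer class of the point.

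**Proposition 4.1.** *Suppose that $\mathcal P$ is birational to a smooth projective variety $Y$ with $Y(\mathbf A_k)^{\rm Br}\ne\emptyset$. Then there are an extension $L/k$ of odd degree and a point of $B(L)$ whose fibres $P$ and $J=\prod J_\nu$ have the following properties.*

* *The class of $P$ lies in the maximal divisible subgroup of $\text{Ш}(J/L)[2^\infty]$.*
* *Each $J_\nu$ with $\delta_\nu\ne0$ has $2^\infty$-Selmer corank 1.*

*If $k=\mathbf Q$ and all roots of $f$ lie in $\mathbf Q^\times$, one can take $L=\mathbf Q$.*

The construction of $L$ is Salberger's device, in the form developed by Harpaz and Wittenberg [HW16]. We give a direct version, starting with an approximation lemma.

**Lemma 4.2.** *Let $K/k$ be finite Galois and let $k\subset F\subset K$. Let $S$ be a finite set of places of $k$ containing the archimedean places and those ramified in $K$. Suppose that $(\xi_v)\in\prod_{v\in S}(F\otimes k_v)^\times$ has trivial Artin symbol in ${\rm Gal}(K/F)^{\rm ab}$. Then there is $\xi\in F^\times$, arbitrarily close to the $\xi_v$, that is a unit above every place outside $S$ not completely split in $K$.*

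*Proof.* Let $\Sigma$ be the set of places outside $S$ that split completely in $K$. Let $H\subset\mathbf I_F$ be the closed subgroup generated by $F^\times$ and the ideles supported above $\Sigma$. It suffices to show that $H$ contains $(\xi_v)$, extended by 1 outside $S$.

Let $\chi$ be a character of $\mathbf I_F/H$. The Hecke character $\chi\circ N_{K/F}$ is trivial at almost all primes of $K$ of absolute degree one. Its $L$-function therefore has a pole at 1, so it is the trivial character. Hence $\chi$ factors through ${\rm Gal}(K/F)^{\rm ab}$ and kills $(\xi_v)$. Pontryagin duality finishes the proof. ∎

### Proof of Proposition 4.1

We may assume $\delta\neq0$. Choose a finite Galois extension $E/k$ that contains $\sqrt{-1}$ and the roots of $f$, and that kills $\delta$. Put $G={\rm Gal}(E/k)$.

**Step 1. Brauer classes on $\mathcal P$.** Over $\bar k$ the map $\mathcal P\to B$ has a section, and ${\rm Pic}\,B_{\bar k}=0$. Hence ${\rm Pic}\,\mathcal P_{\bar k}={\rm Pic}_{\mathcal P/B}(B_{\bar k})$. The principal polarisation identifies ${\rm Pic}^0_{\mathcal P/B}$ with $\mathcal J$. We obtain a Galois-equivariant map $M\to{\rm Pic}\,\mathcal P_{\bar k}$.

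The Hochschild–Serre spectral sequence gives an exact sequence
$${\rm Br}_1\mathcal P\to H^1(k,{\rm Pic}\,\mathcal P_{\bar k})\to H^3(k,\bar k[B]^\times).$$
The module $\bar k[B]^\times$ is the direct sum of $\bar k^\times$ and the permutation module with basis $d$ and the $b-\theta_i$. For every number field $F$ we have $H^3(F,\bar F^\times)=H^3(F,\mathbf Z)=0$ [Mi06, I.4]. So the last group vanishes.

For each $\beta$ in the finite group $H^1(G,M)$, choose $\tilde\beta\in{\rm Br}_1\mathcal P$ lifting its image. Choose a finite Galois extension $K/k$ containing $E$ over which all the $\tilde\beta$ vanish.

Call a place of $k$ *split* if it splits completely in $K$. Over any extension of the completion at a split place, every fibre of $\mathcal P$ has a point, and every $\tilde\beta$ evaluates to zero.

**Step 2. Local points.** We use Harari's formal lemma [Ha94; CS21, §13.4] in the following form. If $Y(\mathbf A_k)^{\rm Br}\ne\emptyset$, then any dense open $Y^\circ\subset Y$ has an adelic point orthogonal to any given finite subset of ${\rm Br}\,Y^\circ$.

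Apply it to a common open subset of $Y$ and $\mathcal P$ on which $b\ne0$, with the following classes:

* the $\tilde\beta$;
* the cyclic algebras $(\chi,d)$ and $(\chi,b)$, for all characters $\chi\colon{\rm Gal}(K/k)\to\mathbf Q/\mathbf Z$;
* the classes ${\rm cores}_{k(\theta_i)/k}(\chi,b-\theta_i)$, for all roots $\theta_i$ and all characters $\chi\colon{\rm Gal}(K/k(\theta_i))\to\mathbf Q/\mathbf Z$.

Choose a large finite set $S$ containing the archimedean places, those above 2, and those ramified in $K$. Outside $S$, we require that $f$ be integral with unit discriminant and that the $\gamma_\nu$ be units. We also require that the torsor $\mathcal P$ and the classes $\tilde\beta$ extend over $\mathcal O_{k,S}[b,d,1/(df(b))]$.

If $S$ is large enough, the adelic point gives points $P_v\in\mathcal P(k_v)$ for $v\in S$, lying over points $(b_v,d_v)$, with
$$\sum_{v\in S}{\rm inv}_v\,\tilde\beta(P_v)=0\qquad(\beta\in H^1(G,M)).\tag{9}$$
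Moreover, the families $(d_v)$, $(b_v)$ and $(b_v-\theta_i)$ have trivial Artin symbols, as required in Lemma 4.2.

For each root $\theta_i$, choose a different split place $w_i\notin S$ and an embedding $K\subset k_{w_i}$. Put $d_{w_i}=1$, and choose $b_{w_i}\ne0$ so that $b_{w_i}-\theta_i$ is a uniformiser. Choose any point $P_{w_i}$ in the fibre, and add the $w_i$ to $S$. This preserves (9) and the triviality of the Artin symbols.

**Step 3. A global fibre.** We construct an extension $L/k$ of degree $n$ prime to $2[K:k]$, and a point $(b,d)\in B(L)$, with the following properties.

(i) Every $v\in S$ splits completely in $L$. At each place above $v$, the point $(b,d)$ is as close as we please to $(b_v,d_v)$.

(ii) Above every non-split place outside $S$, the element $b$ is integral and $d\,f(b)$ is a unit.

Lemma 4.2 provides $d\in k^\times$. To construct $L$ and $b$, fix $n>\deg f$ prime to $2[K:k]$, and two split places $v_0,v_1\notin S$. For $v\in S$, let $h_v\in k_v[t]$ be monic of degree $n$, with distinct roots in $k_v$ close to $b_v$. Let $h_{v_1}\in k_{v_1}[t]$ be monic and irreducible of degree $n$.

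For $v\in S$, the element $-h_v(\theta)$ is close to $(b_v-\theta)^n$. Apply Lemma 4.2 to each field factor of $R$. We get $\xi\in R^\times$ that is close to $h_v(\theta)$ for $v\in S\cup\{v_1\}$ and is a unit above the non-split places outside $S$. Write $\xi=h_0(\theta)$ with $\deg h_0<\deg f$. Then $h_0$ is integral at those non-split places.

By strong approximation away from $v_0$, choose a monic polynomial $h_1$ of degree $n-\deg f$ that is integral outside $S\cup\{v_0,v_1\}$ and close to the quotient of $h_v$ by $f$ for $v\in S\cup\{v_1\}$.

The monic polynomial $h=h_0+fh_1$ is close to each $h_v$. In particular it is irreducible. Put $L=k[t]/(h)$, and let $b$ be the class of $t$. Then (i) holds. Property (ii) follows from the integrality of $h$ and the identity $N_{L/k}f(b)=\pm N_{R/k}\,\xi$.

*The case where $k=\mathbf Q$ and all $\theta_i\in\mathbf Q^\times$.* Here we instead use the following consequence of a theorem of Matthiesen [Ma18]; see [HW16, Conjecture 9.1 and Theorem 9.14].

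> Let $K/\mathbf Q$ be finite Galois. Let $a_i\in\mathbf Q$ be finitely many distinct numbers, and let $\xi_i\in\mathbf Q^\times$. Let $S'$ be a finite set of places containing $\infty$, the primes ramified in $K$, and the primes where some $\xi_i$ is not a unit. For $v\in S'$, let $s_v\in\mathbf Q_v$ be such that each $(s_v-a_i)/\xi_i$ is a norm from $(K\otimes\mathbf Q_v)^\times$. Then there is $s\in\mathbf Q$, arbitrarily close to the $s_v$, such that every prime outside $S'$ at which some $s-a_i$ has positive valuation splits completely in $K$.

We may assume that the $\theta_i$ are $S$-units. Take $a_0=0$, $a_i=1/\theta_i$, and $s_v=1/b_v$ for $v\in S$. Each family $(s_v-a_i)_{v\in S}$ has trivial Artin symbol. Let $\xi_i$ approximate it as in Lemma 4.2.

Form $S'$ by adding to $S$ the split primes where some $\xi_i$ is not a unit. At these primes choose any $s_v$ different from all the $a_i$. The quoted result gives $s$, and we put $b=1/s$. At a non-split prime outside $S$, the numbers $s$ and $s-a_i$ have the same valuation. So $b-\theta_i=-\theta_i(s-a_i)/s$ is a unit there. Thus (i) and (ii) hold with $L=\mathbf Q$ and $n=1$.

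**Step 4. Checking the hypotheses of Theorem 2.1.** Let $J$ and $P$ be the fibres at $(b,d)$. We work over $L$ with the extension $LE$. Its Galois group is $G$, since $n$ is prime to $[E:k]$.

*Local solubility and (b).* We choose local points on $P$ as follows.

* Above a split place, choose any point. All the $\tilde\beta$ vanish on it.
* Above a non-split $v\in S$, property (i) and the smoothness of $\mathcal P\to B$ give a point close to $P_v$. The $\tilde\beta$ have the same values there as at $P_v$.
* At the other places, property (ii), Lang's theorem and Hensel's lemma give an integral point. All the $\tilde\beta$ vanish on it.

Thus $\delta\in V_0(J)$. Let $\beta\in V_0(J)$. The class $\tilde\beta|_P\in{\rm Br}_1P$ lifts the image of $\beta$ in $H^1(L,{\rm Pic}\,P_{\bar L})$. By the homogeneous space definition of the Cassels–Tate pairing [PS99], $\langle\delta,\beta\rangle_J$ is the sum of the invariants of $\tilde\beta$ at the chosen points. This is $n$ times the sum (9), so it is zero.

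*Condition (a).* Let $\theta_i$ be a root of $f_\nu$. At a place above $w_i$, the other factors $J_\mu$ have good reduction. The curve defining $J_\nu$ has geometrically irreducible reduction with one node, where the branch points $b$ and $\theta_i$ meet. This node has thickness 2, because $b-\theta_i$ is a uniformiser.

The component group therefore has order 2, and the vanishing cycle reduces to $\epsilon_i$ modulo 2. By the Picard–Lefschetz formula, a generator $\tau$ of tame inertia acts on the Tate module as the square of the transvection in this cycle. Since $\tau\in G_{LE}$, the group $\Phi(J)$ contains
$$\varphi_\tau=T_i\colon m\longmapsto e(m,\epsilon_i)\,\epsilon_i .\tag{10}$$

Number the roots of $f_\nu$ from $1$ to $2g+1$. The sum of the corresponding $T_i$ is the projection onto $M_\nu$. Also $T_jT_i(m)=e(m,\epsilon_i)\epsilon_j$ for $j\ne i$. Hence $\Phi(J)$ contains 1 and generates $\prod{\rm End}(M_\nu)$.

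Let $\varphi\in\Phi(J)$. Since each $T_i$ has rank one, the polynomial
$$\det\Big(\varphi+\sum_{i\le2g}x_iT_i\ \Big|\ M_\nu\Big)$$
has degree at most one in each $x_i$. The coefficient of $x_1\cdots x_{2g}$ is $\det(1+T_{2g+1})=1$. So this polynomial is nonzero at some point of $\mathbf F_2^{2g}$.

Doing this for each $\nu$, we write $\varphi$ as an invertible element of $\Phi(J)$ plus a sum of operators $T_i$. Each $T_i=1+(1+T_i)$ is itself a sum of two invertible elements of $\Phi(J)$. This proves (a).

*Condition (c).* Suppose (c) fails for $J_\nu$, and choose a root $\theta_i$ of $f_\nu$. Let $S''$ consist of $S$ and the places below the bad places of $J$. By Lemma 4.2, choose $\eta\in k^\times$ that is a nonsquare unit at $w_i$, is close to 1 at the other places of $S''$, and is a unit at the non-split places outside $S''$.

Replacing $d$ by $d\eta$ does not affect the proofs of (a) and (b). We compute its effect on the parities using (F3).

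Away from $w_i$, a local term can be nonzero only at a good place of $J$ where $\eta$ has odd valuation. Such a place splits in $LE$. By the computation (1), its term for any factor $J_\mu$ is $\dim M_\mu$, which is even. Above $w_i$, the terms for $\mu\ne\nu$ vanish by (F1).

It remains to consider $J_\nu$ over a completion $F$ of $L$ above $w_i$. Let $W,W'\subset H^1(F,M_\nu)$ be the Kummer images for $J_\nu$ and $J_\nu^\eta$. Choose another root $\theta_j$ of $f_\nu$, and let $\alpha\in W$ be the Kummer class of $\epsilon_j$. By (10), its value on inertia is $\epsilon_i$.

The group $J_\nu(F^{\rm nr})/2$ has order 2, so the values of $W$ on inertia span exactly $\mathbf F_2\epsilon_i$. By (F1), the unramified part of $W$ is then the group $W^0$ of unramified homomorphisms with values in $\epsilon_i^\perp$. The same argument applies to the twist. Hence
$$W=W^0\oplus\mathbf F_2\,\alpha,\qquad W'=W^0\oplus\mathbf F_2\,(\alpha+\chi_\eta\cdot\epsilon_j).$$
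The class $\chi_\eta\cdot\epsilon_j$ is unramified and does not lie in $W^0$. So $W\cap W'=W^0$, and the local term is 1.

There are $n$ places above $w_i$, and $n$ is odd. Thus the parity changes for $J_\nu$ and for no other factor. Repeating this where necessary gives (c).

Finally, apply Theorem 2.1 to the product of the $J_\nu$ with $\delta_\nu\ne0$. These classes remain nonzero over $L$, since $n$ is odd. The theorem gives $d'\in L^\times$. The factors of the torsor with $\delta_\nu=0$ are trivial for every twist, so the point $(b,dd')$ has the required properties. ∎

## 5. Proofs of the main theorems

### Proof of Theorem A

By [Sk10, §2], there are a monic separable quintic $f$ and an element $\delta\in R^\times$, where $R=k[t]/(f)$, such that $X\subset\mathbf P(R)$ is given by
$${\rm Tr}_{R/k}\frac{\delta x^2}{f'(\theta)}={\rm Tr}_{R/k}\frac{\theta\,\delta x^2}{f'(\theta)}=0 .$$
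By Euler's identities, these equations say that $\delta x^2=u(\theta)$ for a polynomial $u$ of degree at most 2. This defines a map $X\to\mathbf P^2$, $x\mapsto[u]$. Its generic fibre is an $M$-torsor of class $u(\theta)\delta$.

Form the family of §4 with $r=1$ and $\gamma_1=1$. We show that $\mathcal P$ is birational to $X\times\mathbf P^2$. This is a form of the construction in [MS].

A general point of $\mathcal J$ is uniquely of the form $[D-\infty_+-\infty_-]$, with $D$ effective of degree 2. The divisor $D$ is given by a monic quadratic $u$ and a polynomial $y=y_0+y_1t$ with
$$y^2\equiv d(t-b)f(t)\pmod u .$$
Conversely, a general pair $(u,y)$ determines the linear polynomial $d(t-b)$, namely as $y^2/f$ modulo $u$. Therefore $k(\mathcal J)=k(\mathbf P^2)(y_0,y_1)$.

By (8), the generic fibre of $\mathcal P\to\mathcal J$ also has class $u(\theta)\delta$. So it is the base change of the generic fibre of $X\to\mathbf P^2$. Hence $k(\mathcal P)=k(X)(y_0,y_1)$, as claimed.

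Suppose that $X(\mathbf A_k)^{\rm Br}\ne\emptyset$. Apply Proposition 4.1 with $Y=X\times\mathbf P^2$ to obtain $L$, $J$ and $P$. If the class of $\delta$ is zero, then $P$ is trivial. Otherwise $J$ has $2^\infty$-Selmer corank 1, so $\text{Ш}(J/L)[2^\infty]$ is finite by hypothesis. Its divisible subgroup is then zero, and again $P$ is trivial.

Thus the smooth variety $\mathcal P$ has an $L$-point. By the Lang–Nishimura lemma, $X(L)\ne\emptyset$.

Write $X=\{Q_1=Q_2=0\}$. The form $Q_1+tQ_2$ is isotropic over $L(t)$. Since $[L:k]$ is odd, it is isotropic over $k(t)$ by Springer's theorem. The Amer–Brumer theorem [Br78] says that $Q_1$ and $Q_2$ then have a common nontrivial zero over $k$. So $X(k)\neq\emptyset$, and density in $X(\mathbf A_k)^{\rm Br}$ follows from [SS91, Theorem 0.1]. ∎

### Proof of Theorem B

After changing the basis of the pencil, the threefold $X$ is given by
$$\sum_{i=1}^6a_ix_i^2=\sum_{i=1}^6a_i\theta_ix_i^2=0,$$
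with $a_i\in\mathbf Q^\times$ and distinct $\theta_i\in\mathbf Q^\times$. Put
$$f_1=\prod_{i\le3}(t-\theta_i),\quad f_2=\prod_{i\ge4}(t-\theta_i),\quad \delta_1=\big(a_if_1'(\theta_i)\big)_{i\le3},\quad \delta_2=\big(-a_if_2'(\theta_i)\big)_{i\ge4}.$$
Form the family of §4 with $\gamma_\nu=N(\delta_\nu)$.

The affine cone over $X$ is birational to the fibre product over $B$ of the two families of curves
$${\rm Tr}\,\frac{\delta_\nu x^2}{f_\nu'(\theta)}=d,\qquad {\rm Tr}\,\frac{\theta\,\delta_\nu x^2}{f_\nu'(\theta)}=bd\qquad(x\in R_\nu).\tag{11}$$
Write $\delta_\nu x^2=u(\theta)$ with $\deg u\le2$. By Euler's identities, (11) says that $u$ has leading coefficient $d$ and that $(t-b)u-df_\nu$ has degree at most one. On a dense open set, write this last polynomial as $s(t_0-t)$. Then (11) is equivalent to
$$(\theta-b)\,\delta_\nu x^2=s(t_0-\theta),\qquad s(t_0-b)=-d\,f_\nu(b).$$
Taking norms shows that $y=\gamma_\nu N(x)(t_0-b)/s$ satisfies
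$$y^2=\gamma_\nu d\,(t_0-b)f_\nu(t_0).$$

Conversely, $(t_0,y)$ determines $s$, $x^2$ and $N(x)$. So the generic fibre of $x\mapsto(t_0,y)$ is an $M_\nu$-torsor of class $\delta_\nu(t_0-\theta)/(b-\theta)$. Take $(b,0)$ as the origin of this elliptic curve. By (8), the family (11) is then birational to its 2-covering attached to $\delta_\nu$. Hence $\mathcal P$ is birational to $X\times\mathbf P^1$.

The threefold $X$ is geometrically rational with geometric Picard group $\mathbf Z$, so its Brauer group consists of constant classes. If $X$ is everywhere locally soluble, Proposition 4.1 therefore applies, with $L=\mathbf Q$.

Each resulting elliptic curve $J_\nu$ with $\delta_\nu\ne0$ in $H^1(\mathbf Q,M_\nu)$ has full rational 2-torsion and $2^\infty$-Selmer corank 1. Its Tate–Shafarevich group is finite by [OA]. Thus $P(\mathbf Q)\ne\emptyset$, and the Lang–Nishimura lemma gives $X(\mathbf Q)\ne\emptyset$. ∎
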